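\documentclass[12pt,a4paper]{article}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{xmp}{Example}
\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}
\newcommand{\Isoc}{\mathrm{Isoc}}
\newcommand{\an}{\mathrm{an}}
\title{Lefschetz theorems for isocrystals without Frobenius structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove the Lefschetz hyperplane theorem for the fundamental group of isocrystals in characteristic $p$.
Let $Y$ be an ample divisor on a projective variety $X$, whose complement is a local complete intersection of dimension $d$.
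When $d \geq 2$, restriction to $Y$ preserves the monodromy group of every convergent isocrystal, and when $d \geq 3$, it is an equivalence of categories.
We also show that any overconvergent isocrystal on a smooth variety keeps its monodromy group on some smooth curve.
No Frobenius structure, no condition on exponents and no lifting of the variety is required.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

\subsection*{State of the art}

If $Y$ is an ample divisor on a smooth projective variety $X$, then the map $\pi_1(Y) \to \pi_1(X)$ is onto when $\dim X \geq 2$ and bijective when $\dim X \geq 3$.
For the \'etale fundamental group, this was proved by Grothendieck in \cite{SGA2}, and it settles the case of lisse $\ell$-adic sheaves in every characteristic.
In characteristic $p$, the $p$-adic counterparts of these sheaves are the convergent and overconvergent isocrystals (\cite{Berthelot96}, \cite{LeStum07}).
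They are not representations of the \'etale fundamental group.
They have a tannakian fundamental group of their own (\cite{Crew92}), and the problem is to prove a Lefschetz theorem for this group.
We refer to the survey \cite{Esnault17} of H\'el\`ene Esnault for the various Lefschetz theorems and their place in Deligne's program.

The closest earlier work is due to Tomoyuki Abe and Esnault.
They show in \cite{AbeEsnault19} that an irreducible overconvergent $F$-isocrystal on a smooth variety over a finite field stays irreducible on a suitable curve.
A cohomological argument gives full faithfulness of restriction for isocrystals with unipotent monodromy at infinity, and in particular in the smooth projective case.
Full faithfulness does not prevent new subobjects from appearing on the curve.
These are ruled out with the help of class field theory, so that Frobenius plays an essential role.
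Kiran Kedlaya gave another approach over finite fields in \cite{Kedlaya22}, and Marco D'Addezio proved in \cite{DAddezio23} a Lefschetz theorem for tame overconvergent $F$-isocrystals over larger fields.

As far as we know, two questions have remained open.
The first one is whether monodromy groups are preserved in the absence of a Frobenius structure, even on a smooth projective surface.
The second one is whether an isocrystal on $Y$ extends to $X$ when $\dim X \geq 3$, even with a Frobenius structure.
Grothendieck's method does not apply as it stands.
The variety $X$ need not lift to characteristic zero, and an isocrystal on $Y$ lives on an open tube, where it comes with no integral structure.

\subsection*{The main results}

We answer both questions over any perfect field $k$ of characteristic $p$.

Let $X$ be a projective variety and $Y$ the zero locus of a section of an ample line bundle.
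Assume that $X \setminus Y$ is a local complete intersection of pure dimension $d$.
Nothing is required of the singularities of $Y$, or of those of $X$ along $Y$.
The \emph{hyperplane theorem} (theorem \ref{hyper}) states that the restriction functor on convergent isocrystals
\[
\Isoc(X) \to \Isoc(Y)
\]
is fully faithful with essential image stable under subquotients when $d \geq 2$, and that it is an equivalence when $d \geq 3$.
In tannakian terms, the morphism
\[
\pi_1^{\mathrm{isoc}}(Y) \to \pi_1^{\mathrm{isoc}}(X)
\]
is faithfully flat in the first case and an isomorphism in the second.
The same statements follow for $F$-isocrystals.

On an open variety, wild ramification forces the curve to depend on the isocrystal.
The \emph{curve theorem} (theorem \ref{curve}) states that, if $E$ is any overconvergent isocrystal on a smooth geometrically connected variety $X$ of dimension at least $2$, then there is a smooth geometrically connected curve $C \subset X$ such that $E$ and $E_{|C}$ generate equivalent tensor categories.
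In particular, they have the same monodromy group, and $E_{|C}$ is irreducible if $E$ is.
On affine space, we obtain an explicit and optimal bound for the degree of the equations of $C$ in terms of the ramification of $E$ (theorem \ref{affine}).
We do not address the extension of isocrystals in the open case.

Both theorems are instances of Hartogs' phenomenon.
The complement of $Y$ is affine, so that a neighborhood of its tube can be studied by means of finite covers of polydiscs.
The tube of $Y$ corresponds to an outer shell of these polydiscs, and analytic objects extend inwards from such a shell.

\subsection*{Content}

Section one contains the extension theorems on a polydisc, for sections, vector bundles, subbundles and connections.

In section two, we recall the description of isocrystals by means of tubes, and the criterion that we use in order to compare monodromy groups.

Section three treats projective varieties.
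We cut a slice in the tube of $X$, on which the results of section one apply, and we retract a neighborhood of the tube of $X \setminus Y$ onto this slice.

Section four treats open varieties.
We measure the ramification of an isocrystal on affine space by its radius of convergence, prove the curve theorem there, and deduce the general case.

\subsection*{Notations/conventions}

\begin{enumerate}
\item
We fix a complete discretely valued field $K$ of characteristic zero, with valuation ring $\mathcal V$, uniformizer $\pi$ and perfect residue field $k$ of characteristic $p > 0$.
A \emph{variety} is a separated $k$-scheme of finite type.
\item
Analytic spaces are Hausdorff strictly $K$-analytic Berkovich spaces.
Coherent modules are taken for the $G$-topology.
They are the same as on the associated rigid variety, and can be glued along open coverings as well as finite coverings by closed analytic domains (\cite{Berkovich93}, sections 1.3 and 1.6).
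\emph{Smooth} means that the associated rigid variety is smooth, so that a boundary is allowed.
\item
A \emph{radius} is an element of $|K^\times|^{\mathbb Q}$.
We write $\|x\| := \max_i |x_i|$ for a tuple $x$, and $\mathbb D^d(\rho)$ for the closed polydisc of radius $\rho$.
A \emph{polydisc} is a finite, possibly empty, product of closed discs of various radii.
\item
A \emph{subbundle} of a vector bundle is a submodule which is locally a direct summand.
We write $\widetilde M$ for the coherent module associated to a finite module $M$ over an affinoid algebra.
On a connected smooth space, a section of a vector bundle that vanishes on a non-empty analytic domain is zero (the \emph{identity principle}).
\item
A \emph{$\nabla$-module} on a smooth space is a coherent module with an integrable connection.
It is a vector bundle, and $\nabla$-modules form an abelian category.
Hence, on a connected space, a horizontal map which is bijective at one point is bijective, and two $\nabla$-submodules with the same fiber at one point are equal.
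We refer to this as \emph{rigidity}.
\end{enumerate}

\section{Extension across a polydisc}

The statements of this section are non-archimedean forms of classical theorems in several complex variables (\cite{Siu74}).
Results of this kind in rigid geometry go back to Bartenwerfer and L\"utkebohmert (see \cite{Lutkebohmert22}).
We give full proofs of the versions that we need.

\subsection{Sections} \label{shells}

Let $\rho$ be a radius and $\Delta$ a polydisc of parameters.
We set
\[
D := \mathbb D^d(\rho) \times \Delta \quad \text{and} \quad R := \Gamma(D, \mathcal O),
\]
and call $t = (t_1, \ldots, t_d)$ the coordinates on the first factor.
For a radius $\sigma \leq \rho$, the \emph{shell} $D_\sigma \subset D$ is defined by $\|t\| \geq \sigma$.
The thinnest shell is the \emph{sphere} $S := D_\rho$.

The shell $D_\sigma$ is the union over $i$ of the domains defined by $|t_i| = \|t\| \geq \sigma$.
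Each of them is the product of an annulus and a polydisc, and contains the torus $|t_1| = \cdots = |t_d| = \rho$.
In particular, $D_\sigma$ is connected.

Recall that a finite $R$-module is reflexive if and only if it is the kernel of a map between finite free modules.

\begin{lem} \label{hartogs}
If $d \geq 2$ and $M$ is a finite reflexive $R$-module, then $M \simeq \Gamma(D_\sigma, \widetilde M)$ for all $\sigma \leq \rho$.
\end{lem}

\begin{proof}
Both sides are left exact in $M$, so that we can take $M = R$.
On the domain $|t_i| = \rho$, a function on $D_\sigma$ is a Laurent series in $t$ where only $t_i$ may have a negative exponent.
These $d$ series agree on the torus.
Since $d \geq 2$, there is no negative exponent at all.
The function thus agrees with an element of $R$ on $S$, and on $D_\sigma$ by the identity principle.
\end{proof}

\subsection{Vector bundles}

The next proof follows the algebraization method of \cite{SGA2}.
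A vector bundle need not have a locally free formal model, but the defect is killed by a power of $\pi$.
Much more general results in this direction can be found in the chapter \emph{Algebraic and Formal Geometry} of \cite{Stacks}.

\begin{prop} \label{sphere}
If $d \geq 3$, then any vector bundle $\mathcal E$ on $S$ is the restriction of $\widetilde M$ for some finite reflexive $R$-module $M$.
\end{prop}

\begin{proof}
By lemma \ref{generated} below, there is a surjection $\mathcal O_S^m \to \mathcal E^\vee$.
Its kernel is a vector bundle, hence a quotient of some $\mathcal O_S^n$.
Dually, $\mathcal E$ is the kernel of a map $\mathcal O_S^m \to \mathcal O_S^n$.
The matrix of this map has entries in $R$ by lemma \ref{hartogs}, and we let $M$ be its kernel in $R^m$.
\end{proof}

\begin{lem} \label{generated}
If $d \geq 3$, then any vector bundle $\mathcal E$ on $S$ is generated by finitely many global sections.
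\end{lem}

\begin{proof}
This can be checked after a finite extension of $K$, and we assume that all the radii of $D$ are equal to $1$.
Let $\mathcal R := \mathcal V\langle t, s \rangle$, where $s$ denotes the coordinates on $\Delta$.
Then $S$ is the generic fiber of the complement $\mathfrak S$ of the locus $t = 0$ in $\mathrm{Spf}(\mathcal R)$.
Choose a coherent module $\mathcal G$ on $\mathfrak S$ with generic fiber $\mathcal E^\vee$ (\cite{BoschLutkebohmert93}, section 5), and set
\[
\mathcal F := \mathcal Hom(\mathcal G, \mathcal O), \quad \mathcal F_n := \mathcal Hom(\mathcal G, \mathcal O/\pi^n), \quad \mathcal T := \mathcal Ext^1(\mathcal G, \mathcal O).
\]
The module $\mathcal F$ is a model of $\mathcal E$ without $\pi$-torsion.
The generic fiber of $\mathcal T$ is zero, so that $\pi^a \mathcal T = 0$ for some $a$.
We have exact sequences
\[
0 \to \mathcal F/\pi^n \to \mathcal F_n \to \mathcal T,
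\]
and the reduction map $\mathcal F_{a+1} \to \mathcal F_1$ induces multiplication by $\pi^a$ on $\mathcal T$.
It therefore takes its values in $\mathcal F/\pi$.
In other words, the projection $\mathcal F \to \mathcal F/\pi$ factors through $\mathcal F_{a+1}$.

We claim that $\mathrm H^1(\mathfrak S, \mathcal F_n)$ is a finite $\mathcal R$-module supported on $t = 0$.
The reduction of $\mathfrak S$ modulo $\pi^n$ is quasi-affine, so that $\mathcal G/\pi^n$ has a global finite presentation.
By duality, we get an exact sequence
\[
0 \to \mathcal F_n \to (\mathcal O/\pi^n)^q \to \mathcal Q \to 0 \quad \text{with} \quad \mathcal Q \subset (\mathcal O/\pi^n)^{q'}.
\]
Since $d \geq 3$, we have $\mathrm H^0(\mathfrak S, \mathcal O/\pi^n) = \mathcal R/\pi^n$ and $\mathrm H^1(\mathfrak S, \mathcal O/\pi^n) = 0$.
Thus $\mathrm H^1(\mathfrak S, \mathcal F_n)$ is a quotient of $\mathrm H^0(\mathfrak S, \mathcal Q) \subset (\mathcal R/\pi^n)^{q'}$, and it is finite.
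It vanishes when $t_i$ is inverted because the open subset $t_i \neq 0$ is affine.
This proves the claim.

Let now $H := \mathrm H^1(\mathfrak S, \mathcal F)$.
The module $H/\pi H$ is the image of $H$ in $\mathrm H^1(\mathfrak S, \mathcal F/\pi)$, hence a subquotient of $\mathrm H^1(\mathfrak S, \mathcal F_{a+1})$.
It is therefore finite and supported on $t = 0$.
Using the covering by the open subsets $t_i \neq 0$, write $H$ as the cokernel of the \v Cech differential $C^0 \to Z^1$.
There is a map $\mathcal R^m \to Z^1$ such that $C^0 \oplus \mathcal R^m \to Z^1$ is surjective modulo $\pi$.
Its source is $\pi$-adically complete and its target is separated, so that it is surjective.
Hence $H$ is finite.
It follows that the kernel $H[\pi]$ of $\pi$ is supported on
\[
\mathrm{Supp}(H) \cap V(\pi) = \mathrm{Supp}(H/\pi H),
\]
and is killed by a power of the ideal $(t_1, \ldots, t_d)$.

Finally, $H[\pi]$ is the cokernel of $\mathrm H^0(\mathfrak S, \mathcal F) \to \mathrm H^0(\mathfrak S, \mathcal F/\pi)$.
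The module $\mathcal F/\pi$ is generated by its global sections, and at each point of $\mathfrak S$, one of the $t_i$ is invertible.
Thus finitely many global sections of $\mathcal F$ generate $\mathcal F/\pi$.
They generate $\mathcal F$ by Nakayama's lemma, and therefore also $\mathcal E$.
\end{proof}

\subsection{Subbundles}

A subbundle extends under a weaker hypothesis than an abstract bundle.
In this subsection, we write $D = \mathbb D^1(\rho) \times \Delta$ and call $y$ the first coordinate.

\begin{dfn}
A \emph{Hartogs figure} is a connected analytic domain $H \subset D$ that contains the domain $|y| = \rho$, as well as the whole fiber of $D$ over some point $\xi \in \Delta$ at which no non-zero element of $\Gamma(\Delta, \mathcal O)$ vanishes.
\end{dfn}

\begin{xmp}
\begin{enumerate}
\item
The union of the domain $|y| = \rho$ and of $\mathbb D^1(\rho) \times \Delta'$, where $\Delta' \subset \Delta$ is a concentric polydisc of smaller radii, is a Hartogs figure.
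We can take for $\xi$ the Gauss point of $\Delta'$.
\item
In the situation of subsection \ref{shells} with $d \geq 2$, any connected analytic domain that contains $S$ is a Hartogs figure.
We can take $y = t_1$, and for $\xi$ the Gauss point of $\mathbb D^{d-1}(\rho) \times \Delta$.
\end{enumerate}
\end{xmp}

\begin{prop} \label{levi}
Let $H \subset D$ be a Hartogs figure, $\mathcal E$ a vector bundle on $D$ and $\mathcal F$ a subbundle of $\mathcal E_{|H}$.
Let $N$ be the module of all global sections of $\mathcal E$ whose restriction to $H$ lies in $\mathcal F$.
Then $\widetilde N_{|H} = \mathcal F$.
\end{prop}

\begin{proof}
The formation of $N$ commutes with finite extensions of $K$.
The figure stays connected after such an extension, because each component meets the geometrically connected domain $|y| = \rho$.
We can thus assume that all the radii of $D$ are equal to $1$.
Set
\[
B := \Gamma(\Delta, \mathcal O) = K\langle s \rangle, \quad R := B\langle y \rangle, \quad R_1 := B\langle y, y^{-1} \rangle, \quad M := \Gamma(D, \mathcal E).
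\]
On $|y| = 1$, the subbundle $\mathcal F$ is given by a direct summand $N_1$ of $R_1 \otimes_R M$, of some rank $e$.
The ring $\mathcal V\langle s, y, y^{-1} \rangle$ is regular, and its Picard group is trivial because this is so modulo $\pi$.
Hence $R_1$ is factorial and $\bigwedge^e N_1$ is free.
Write $\bigwedge^e M$ as a direct summand of $R^q$.
A generator of $\bigwedge^e N_1$ is then a unimodular vector $v \in R_1^q$.

Let $L$ be the completed residue field of $\xi$, so that $B \subset L$.
The ring $L\langle y \rangle$ is principal.
On the fiber over $\xi$, the line bundle $\bigwedge^e \mathcal F$ is therefore generated by a vector of $L\langle y \rangle^q$, and this vector has the form $uv$ for a unit $u$ of $L\langle y, y^{-1} \rangle$.
By lemma \ref{toeplitz} below, there is a non-zero $f \in R_1$ such that $fv \in R^q$.

The Pl\"ucker coordinates of $N_1$ are thus proportional to elements of $R$, which means that $\mathrm{Frac}(R_1) \otimes N_1$ comes from a subspace $V$ of $\mathrm{Frac}(R) \otimes M$.
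The quotient of $M$ by $M \cap V$ is torsion free, so that $M \cap V$ is the kernel of a map $\psi \colon M \to R^{q'}$.
This map kills $\mathcal F$ on $|y| = 1$, and on $H$ by the identity principle.
On $H$, the quotient $\ker(\psi)/\mathcal F$ is a submodule of generic rank zero of the vector bundle $\mathcal E/\mathcal F$.
It is therefore zero.
The identity principle shows also that $N = \ker(\psi)$.
\end{proof}

\begin{lem} \label{toeplitz}
With the above notations, let $v \in R_1^q$ be unimodular.
If $uv \in L\langle y \rangle^q$ for a unit $u$ of $L\langle y, y^{-1} \rangle$, then $fv \in R^q$ for some non-zero $f \in R_1$.
\end{lem}

\begin{proof}
We have $u = cy^m(1+g)$ with $c \in L^\times$, $m \in \mathbb Z$ and $g$ of Gauss norm less than $1$.
By successive approximation, $1+g$ is the product of a unit of $L\langle y \rangle$ and a unit of $L\langle y^{-1} \rangle$.
Dividing by the first one, we may assume that $u \in y^m L\langle y^{-1} \rangle$.

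Choose $w \in R_1^q$ such that $w \cdot v = 1$, and denote by $[-]_{\geq j}$, $[-]_{\leq j}$ and $[-]_{< j}$ the truncations of a Laurent series in $y$.
The formula
\[
T(f) := \big[\, w \cdot [fv]_{\geq 0} \,\big]_{\leq m}
\]
defines a continuous $B$-linear endomorphism of $y^m B\langle y^{-1} \rangle$.
The coefficients of $v$ tend to zero, so that $T(y^j) \to 0$ when $j \to -\infty$.
Choose $J \leq m$ such that $T(y^j)$ has norm at most $1/2$ for all $j < J$.
The operator $T'(f) := T([f]_{<J})$ then has norm at most $1/2$, and we can set
\[
e_j := (1 - T')^{-1} T(y^j) \in y^m B\langle y^{-1} \rangle \quad \text{for} \quad J \leq j \leq m.
\]
The same formulas and the same bound hold over $L$.
There, we have $T(u) = u$ because $[uv]_{\geq 0} = uv$.
If $u = \sum u_j y^j$, this reads $(1 - T')(u) = T([u]_{\geq J})$, that is,
\[
u = \sum_{j=J}^m u_j e_j.
\]
Now, the condition $[\sum c_j e_j v]_{<0} = 0$ is a linear system in finitely many unknowns $c_J, \ldots, c_m$, with coefficients in $B$.
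Since $B \to L$ is injective, its solution $(u_j)$ is an $L$-linear combination of solutions in $B$.
Since $u \neq 0$, one of them gives a non-zero element $f = \sum c_j e_j$.
\end{proof}

\subsection{Connections}

We now pass to finite covers and add a connection, which removes the singularities of the extensions.
We return to the notations of subsection \ref{shells}.
When $\rho > 1$, we denote by $D^\circ$ the open subset of $D$ defined by $\|t\| > 1$.

\begin{prop} \label{cover}
Let $g \colon Z \to D$ be a finite flat morphism with $Z$ smooth.
When $\rho > 1$, set $Z^\circ := g^{-1}(D^\circ)$.
\begin{enumerate}
\item
If $d \geq 2$ and $\rho > 1$, then $\Gamma(Z, E) \simeq \Gamma(Z^\circ, E)$ for any vector bundle $E$ on $Z$.
\item
If $H \subset D$ is a Hartogs figure and $E$ is a $\nabla$-module on $Z$, then any $\nabla$-submodule of $E$ over $g^{-1}(H)$ extends uniquely to a $\nabla$-submodule of $E$.
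\item
If $d \geq 3$ and $\rho > 1$, then any $\nabla$-module $E$ on $Z^\circ$ extends to a $\nabla$-module on $Z$.
\end{enumerate}
\end{prop}

\begin{proof}
In all cases, $g_*E$ is a vector bundle.
The first assertion follows from lemma \ref{hartogs}, because $D^\circ$ is the increasing union of the shells $D_\sigma$ for $\sigma > 1$.

For the second one, apply proposition \ref{levi} to the direct images.
By its very definition, the submodule $N \subset \Gamma(Z, E)$ is stable under the functions and the vector fields on $Z$.
It therefore defines a $\nabla$-submodule of $E$ that extends the given one.
Uniqueness follows from rigidity, since each connected component of $Z$ maps onto $D$.

For the last one, let $1 < \sigma \leq \rho$.
By proposition \ref{sphere}, the restriction of $g_*E$ to the sphere $\|t\| = \sigma$ extends to a reflexive module on $\|t\| \leq \sigma$.
We glue this module with the restriction of $g_*E$ to $D_\sigma$.
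Reflexivity is a local property, and we obtain a finite reflexive $R$-module $M_\sigma$ such that $\widetilde M_\sigma$ and $g_*E$ agree on $D_\sigma$.
Lemma \ref{hartogs} gives
\[
M_\sigma \simeq \Gamma(D_\sigma, g_*E) \simeq \Gamma(S, g_*E).
\]
Thus $M_\sigma$ does not depend on $\sigma$, and it is equal to $M := \Gamma(Z^\circ, E)$.
It follows that $M$ is a finite $\Gamma(Z, \mathcal O)$-module, and that the associated coherent module on $Z$ restricts to $E$ on $Z^\circ$.
Since $\Gamma(Z, \Omega^1)$ is finite projective, the connection of $E$ induces an integrable connection $M \to M \otimes \Gamma(Z, \Omega^1)$.
\end{proof}

\section{Tubes and isocrystals}

This section fixes the language.
The material comes from \cite{Berthelot96} and \cite{LeStum07}.
We use Berkovich spaces as in \cite{LeStum11}, so that strict neighborhoods can be replaced with open neighborhoods.

\subsection{Tubes}

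If $U$ is a subvariety of the special fiber of a formal $\mathcal V$-scheme $P$ of finite type, its \emph{tube} $\tube{U}_P$ is the set of points of $P_K$ that specialize into $U$.
It is open when $U$ is closed.
We will need the \'etale case of the strong fibration theorem.

\begin{thm}[Berthelot] \label{fibration}
Let $u \colon P' \to P$ be a proper morphism of formal $\mathcal V$-schemes of finite type, and $U$ a variety embedded compatibly in both of them.
If $u$ is \'etale in a neighborhood of $U$, then it induces an isomorphism from an open neighborhood of $\tube{U}_{P'}$ in $P'_K$ onto an open neighborhood of $\tube{U}_P$ in $P_K$.
\end{thm}

\begin{proof}
See theorem 1.3.5 of \cite{Berthelot96}, and section 5 of \cite{LeStum17} for a version over a general base.
\end{proof}

When $P$ is the formal projective space $\widehat{\mathbb P}^N_{\mathcal V}$, we simply write $\tube{U}$, and we denote by $\tube{U}_2$ the tube of $U$ embedded diagonally in $P \times P$.
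The fibers of both projections $p_1, p_2 \colon \tube{U}_2 \to \tube{U}$ are open polydiscs.
Two morphisms $\alpha, \beta$ with values in $\tube{U}$ are said to be \emph{congruent} if $(\alpha, \beta)$ takes its values in $\tube{U}_2$.

\begin{xmp}
Let $\alpha$ and $\beta$ be two morphisms to $\mathbb A^{N,\an}_K$ such that $\|\alpha - \beta\| < 1$ everywhere.
They have the same specialization in $\mathbb P^N_k$ at each point.
Hence, if $\alpha$ takes its values in $\tube{U}$, so does $\beta$, and they are congruent.
\end{xmp}

\subsection{Isocrystals}

\begin{dfn}
Let $U$ be a subvariety of $\mathbb P^N_k$.
An \emph{overconvergent isocrystal} on $U$ is the germ along $\tube{U}$ of a $\nabla$-module $E$ for which there exists, on a neighborhood of $\tube{U}_2$, a horizontal isomorphism
\[
\epsilon \colon p_2^*E \simeq p_1^*E
\]
which is the identity on the diagonal.
\end{dfn}

The expansion of $\epsilon$ along the diagonal is the Taylor series of the connection, so that this is the usual notion.
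With germs of horizontal maps, we obtain an abelian tensor category $\Isoc^\dagger(U)$ that does not depend on the embedding.
It is defined for any variety by gluing.
When $U = X$ is closed, $E$ is simply a $\nabla$-module on the open subset $\tube{X}$.
It is then called a \emph{convergent} isocrystal and we write $\Isoc(X)$.

If $\alpha$ and $\beta$ are congruent morphisms from a smooth space, then $\epsilon$ pulls back to a horizontal isomorphism $\epsilon(\alpha, \beta) \colon \beta^*E \simeq \alpha^*E$.
Since open polydiscs are connected, rigidity gives the cocycle relation
\[
\epsilon(\alpha, \beta) \circ \epsilon(\beta, \gamma) = \epsilon(\alpha, \gamma).
\]
For the same reason, $\epsilon$ respects every $\nabla$-submodule.
The subobjects of an isocrystal are thus exactly the germs of its $\nabla$-submodules.

\subsection{Monodromy}

If $X$ is a connected variety and $x \in X(k)$, then the fiber at $x$ makes $\Isoc^\dagger(X)$ a neutral tannakian category over $K$.
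We denote its group by $\pi_1^{\mathrm{isoc}}(X, x)$.
An isocrystal $E$ generates a full subcategory $\langle E \rangle$ under direct sums, tensor products, duals and subquotients.
The group of $\langle E \rangle$ is the \emph{monodromy group} of $E$.

A morphism of tannakian groups is faithfully flat if and only if the corresponding functor is fully faithful with essential image stable under subquotients (\cite{DeligneMilne82}, proposition 2.21).
It is enough to look at subobjects:

\begin{lem} \label{criterion}
Let $\omega$ be an exact functor between abelian categories.
Assume that $\omega$ kills no non-zero object and that, for all $E$, any subobject of $\omega(E)$ comes from a subobject of $E$.
Then $\omega$ is fully faithful and its essential image is stable under subquotients.
\end{lem}

\begin{proof}
Being exact and killing no non-zero object, $\omega$ is faithful and reflects isomorphisms.
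The graph of a morphism $\omega(E) \to \omega(E')$ comes from a subobject $G \subset E \oplus E'$.
The projection $G \to E$ is then an isomorphism, and $E \simeq G \to E'$ lifts the given morphism.
The last assertion is immediate.
\end{proof}

\section{Projective varieties}

In this section, $X$ is a projective variety and $Y$ is the zero locus of a section of an ample line bundle.
We assume that \textbf{$U := X \setminus Y$ is a local complete intersection of pure dimension $d$}.

Isocrystals only depend on reduced structures, and we can replace the section with a power.
We therefore assume that $X$ is closed in $\mathbb P^N_k$ and that $U = X \cap \mathbb A^N_k$.
If $x = (x_1, \ldots, x_N)$ denotes the affine coordinates, then $\tube{U}$ is the closed subset of $\tube{X}$ where $\|x\| \leq 1$, and $\tube{Y}$ is its open complement.

\subsection{A slice of the tube}

We do not try to lift $X$.
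We only arrange for its affine part to be cut out by the right number of equations in a smooth scheme.

\begin{lem} \label{model}
After adding to $x$ some coordinates that vanish on $X$, there exist a closed subscheme $\mathcal M \subset \mathbb A^N_{\mathcal V}$, smooth of pure relative dimension $d+c$, and polynomials $f_1, \ldots, f_c \in \mathcal V[x]$ such that $U$ is the subscheme of $\mathcal M$ defined by $\pi, f_1, \ldots, f_c$.
\end{lem}

\begin{proof}
If $I$ is the ideal of $U$ in $k[x]$, then $I/I^2$ is a projective $\Gamma(U, \mathcal O)$-module.
Choose $Q$ such that $I/I^2 \oplus Q$ is free, of some rank $c$.
There is an \'etale $k[x]$-algebra $A$ with $A/IA = \Gamma(U, \mathcal O)$ over which $Q$ lifts to a finite projective module $Q'$ (\cite{Stacks}, \emph{More on Algebra}, section \emph{Lifting}).
The zero section embeds $U$ in the smooth affine variety $M := \mathrm{Spec}(\mathrm{Sym}_A\, Q')$ with conormal module $I/I^2 \oplus Q$.
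By Nakayama's lemma, after replacing $M$ with an affine neighborhood of $U$, the ideal of $U$ has $c$ generators.
We discard the components of $M$ that miss $U$, so that $M$ has pure dimension $d+c$.

By theorem 6 of \cite{Elkik73}, $M$ lifts to a smooth affine $\mathcal V$-scheme $\mathcal M$, which we can take of pure relative dimension $d+c$.
Lift the coordinates of $U$ to functions on $\mathcal M$, and complete them to a system of generators of the $\mathcal V$-algebra $\Gamma(\mathcal M, \mathcal O)$.
After subtracting from the new generators suitable polynomials in the old ones, they vanish on $U$.
This gives the embedding, and we let $f_1, \ldots, f_c$ lift the equations of $U$ in $M$.
\end{proof}

We fix such data from now on.

\begin{dfn}
The \emph{slice} is the smooth space $Z := \tube{X} \cap \mathcal M_K^\an$.
Its \emph{outer part} is $Z^\circ := Z \cap \tube{Y}$.
\end{dfn}

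\begin{prop} \label{retraction}
There exist an open neighborhood $W$ of $\tube{U}$ in $\tube{X} \cap \mathbb A^{N,\an}_K$ and a morphism $r \colon W \to Z$ such that $\|r(x) - x\| < 1$ on $W$.
In particular, $r$ is congruent to the inclusion of $W$ in $\tube{X}$, and $r^{-1}(Z^\circ) = W \cap \tube{Y}$.
\end{prop}

\begin{proof}
Since $\mathcal M$ is smooth and affine, its tangent bundle has a complement $\mathcal N$ in the trivial bundle $\mathcal M \times \mathbb A^N_{\mathcal V}$.
The morphism
\[
u \colon \mathcal N \to \mathbb A^N_{\mathcal V}, \quad (z, v) \mapsto z + v
\]
is \'etale along the zero section.
Let $P'$ be the $\pi$-adic completion of the closure of the graph of $u$ in $\mathbb P^{2N}_{\mathcal V} \times \mathbb P^N_{\mathcal V}$, and embed $U$ in $P'$ through the zero section.
Theorem \ref{fibration} applies to the projection $P' \to \widehat{\mathbb P}^N_{\mathcal V}$.
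The tube $\tube{U}_{P'}$ is contained in the open subset of $\mathcal N_K^\an$ where $\|v\| < 1$.
Hence $u$ has a section $x \mapsto (r(x), v(x))$ with $\|v(x)\| < 1$ on a neighborhood of $\tube{U}$, which we can take inside $\tube{X}$.
We have $x - r(x) = v(x)$, and the rest follows from the example after theorem \ref{fibration}.
\end{proof}

\subsection{Boxes}

We show here that, near $\tube{U}$, the slice is built from finite covers of polydiscs.

Choose polynomials $t_1, \ldots, t_d \in \mathcal V[x]$ that induce a finite morphism $U \to \mathbb A^d_k$.
For each $i$, some polynomial of the form
\begin{equation} \label{integral}
x_i^m + \sum_{l < m} a_{il}(t)\, x_i^l \quad \text{with} \quad a_{il} \in \mathcal V[T_1, \ldots, T_d]
\end{equation}
vanishes on $U$.
So do the polynomials $F_j(1, x)$, where the $F_j$ are homogeneous liftings of finitely many equations of $X$.
On $\mathcal M$, each of these polynomials is equal to a combination
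\begin{equation} \label{combination}
\pi g_0 + f_1 g_1 + \cdots + f_c g_c \quad \text{with} \quad g_0, \ldots, g_c \in \mathcal V[x].
\end{equation}
Let $e \geq 1$ be a bound for the degrees of all the $a_{il}$ and all the $g_j$ that occur.

\begin{dfn}
A \emph{box} is an affinoid domain of the form
\[
B = \{x \in \mathcal M_K^\an \colon \|f\| \leq \eta,\ \|x\| \leq \lambda,\ \|t\| \leq \rho\},
\]
where the radii satisfy $|\pi| \leq \eta$, $\eta \lambda^e < 1$ and $1 < \rho^e < \lambda$.
\end{dfn}

\begin{lem} \label{boxes}
\begin{enumerate}
\item
A box $B$ is contained in $Z$, the morphism
\[
(t, f) \colon B \to D := \mathbb D^d(\rho) \times \mathbb D^c(\eta)
\]
is finite and flat, and $B \cap Z^\circ$ is the inverse image of $D^\circ$.
\item
The intersection of two boxes is a box.
\item
The interiors of the boxes form, together with $Z^\circ$, an open covering of $Z$.
\end{enumerate}
\end{lem}

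\begin{proof}
On $B$, the combinations \eqref{combination} have absolute value at most $\eta\lambda^e < 1$.
Applied to $F_j(1,x)$, this shows that $B \subset Z$.
Applied to \eqref{integral}, it shows that
\begin{equation} \label{bound}
\|x\| \leq \max(1, \|t\|)^e \quad \text{on } B,
\end{equation}
since otherwise, for some $i$, the term $x_i^m$ would dominate the others and have absolute value greater than $1$.
In particular, $\|x\| \leq \rho^e < \lambda$ on $B$.
Now, $(t, f, x)$ is a closed immersion of $B$ into $D \times \mathbb D^N(\lambda)$.
The morphism of affinoid spaces $B \to D$ has therefore no boundary, and it is finite (\cite{Berkovich90}, corollary 2.5.13).
It is flat because both spaces are smooth of pure dimension $d+c$.
Moreover, $\|x\| \leq 1$ implies $\|t\| \leq 1$, and the converse holds on $B$ by \eqref{bound}.
This proves the first assertion.

For the second one, take the smaller value of each of the three radii.
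For the last one, note that a point of $Z \setminus Z^\circ$ specializes into $U$, so that $\|f\| < 1$, $\|x\| \leq 1$ and $\|t\| \leq 1$ at this point.
It lies in the interior of any box with $\eta > \|f\|$.
\end{proof}

\begin{prop} \label{slice}
Assume that $d \geq 2$.
\begin{enumerate}
\item
If $\Delta$ is a polydisc and $E$ is a vector bundle on $Z \times \Delta$, then any section of $E$ on $Z^\circ \times \Delta$ extends uniquely to $Z \times \Delta$.
\item
If $E$ is a $\nabla$-module on $Z$, then any $\nabla$-submodule of $E_{|Z^\circ}$ extends uniquely to a $\nabla$-submodule of $E$.
\item
If $d \geq 3$, then any $\nabla$-module on $Z^\circ$ extends to a $\nabla$-module on $Z$.
\end{enumerate}
\end{prop}

\begin{proof}
By lemma \ref{boxes} and proposition \ref{cover}, the three assertions hold for a box $B$ and its open subset $B \cap Z^\circ$.
For the first one, we add $\Delta$ to the parameters, and for the second one, we use the Hartogs figure $D^\circ$.

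In the first two cases, the extensions to two boxes agree on their intersection, by uniqueness on this third box.
They glue with the given object on $Z^\circ$.
In the last case, the extensions to two boxes $B$ and $B'$ are identified on $B \cap B' \cap Z^\circ$.
By the first assertion for $B \cap B'$, this identification and its inverse extend uniquely to $B \cap B'$.
Uniqueness shows that the resulting isomorphisms are horizontal and satisfy the cocycle condition.
We can then glue again.
\end{proof}

\subsection{Convergence}

Extending an isocrystal as a $\nabla$-module will be enough, because the Taylor isomorphism follows.

\begin{prop} \label{convergence}
Assume that $d \geq 2$.
If $E$ is a $\nabla$-module on $\tube{X}$ whose restriction to $\tube{Y}$ is a convergent isocrystal on $Y$, then $E$ is a convergent isocrystal on $X$.
\end{prop}

\begin{proof}
Let $\epsilon$ be the Taylor isomorphism on $\tube{Y}_2$, and $\mathbb B$ the open unit polydisc of dimension $N$.
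Consider the morphisms
\[
\alpha, \beta \colon Z \times \mathbb B \to \tube{X}, \quad \alpha(z, v) = z, \quad \beta(z, v) = z + v.
\]
On $Z^\circ \times \mathbb B$, they take their values in $\tube{Y}$ and they are congruent, so that $\epsilon(\alpha, \beta)$ is defined there.
We exhaust $\mathbb B$ by closed polydiscs and apply the first assertion of proposition \ref{slice} to $\epsilon(\alpha, \beta)$ and to its inverse.
We obtain an isomorphism $\Phi \colon \beta^*E \simeq \alpha^*E$ on $Z \times \mathbb B$.
It is horizontal, because its covariant derivative vanishes on $Z^\circ \times \mathbb B$.

With $W$ and $r$ as in proposition \ref{retraction}, the set
\[
W_2 := \{(x, x') \in W \times \mathbb A^{N,\an}_K \colon \|x' - x\| < 1\}
\]
is an open subset of $\tube{X}_2$ that contains $\tube{U}_2$.
Hence $\tube{X}_2 = W_2 \cup \tube{Y}_2$.
On $W_2$, the formula
\[
\epsilon'(x, x') := \Phi\big(r(x),\, x - r(x)\big)^{-1} \circ \Phi\big(r(x),\, x' - r(x)\big)
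\]
defines a horizontal isomorphism $p_2^*E \simeq p_1^*E$ which is the identity on the diagonal.
On $W_2 \cap \tube{Y}_2$, we have $r(x) \in Z^\circ$, and the cocycle relation gives
\[
\epsilon'(x, x') = \epsilon(r(x), x)^{-1} \circ \epsilon(r(x), x') = \epsilon(x, x').
\]
Thus $\epsilon$ and $\epsilon'$ glue to the required isomorphism on $\tube{X}_2$.
\end{proof}

\subsection{The hyperplane theorem}

\begin{thm}[Hyperplane theorem] \label{hyper}
Let $X$ be a projective variety and $Y$ the zero locus of a section of an ample line bundle.
Assume that $X \setminus Y$ is a local complete intersection of pure dimension $d$.
Then the restriction functor $\Isoc(X) \to \Isoc(Y)$ is
\begin{enumerate}
\item fully faithful, with essential image stable under subquotients, when $d \geq 2$,
\item an equivalence of categories when $d \geq 3$.
\end{enumerate}
\end{thm}

\begin{proof}
We use the morphism $r \colon W \to Z$ of proposition \ref{retraction} and the open covering $\tube{X} = W \cup \tube{Y}$.
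Let $i$ denote the inclusion of $W$.
For any isocrystal $E$ on $X$, we have a horizontal isomorphism
\begin{equation} \label{transport}
\epsilon(i, r) \colon r^*(E_{|Z}) \simeq E_{|W}.
\end{equation}
For an isocrystal on $Y$, we have the analogous isomorphism on $W \cap \tube{Y}$, with $Z^\circ$ in place of $Z$.

Assume that $d \geq 2$.
We check the hypotheses of lemma \ref{criterion}.
If $E_{|Y} = 0$, then $E_{|Z} = 0$ by the uniqueness in the second assertion of proposition \ref{slice}.
It follows from \eqref{transport} that $E = 0$.
Let now $F$ be a subobject of $E_{|Y}$.
By the same proposition, $F_{|Z^\circ}$ extends to a $\nabla$-submodule $F_Z$ of $E_{|Z}$.
The image of $r^*F_Z$ under \eqref{transport} is a $\nabla$-submodule of $E_{|W}$.
It is equal to $F$ on $W \cap \tube{Y}$ because $\epsilon$ respects $F$.
By gluing, we obtain a $\nabla$-submodule of $E$, that is, a subobject, which extends $F$.

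Assume that $d \geq 3$ and let $E$ be an isocrystal on $Y$.
By proposition \ref{slice}, $E_{|Z^\circ}$ extends to a $\nabla$-module $E_Z$ on $Z$.
We glue the $\nabla$-module $r^*E_Z$ on $W$ with $E$ along $\epsilon(i, r)$.
The result is a $\nabla$-module on $\tube{X}$ that extends $E$.
It is a convergent isocrystal by proposition \ref{convergence}.
\end{proof}

\begin{cor} \label{groups}
Let $X$ be a connected projective variety which is a local complete intersection of pure dimension $d$.
Let $Y$ be an intersection of $e$ ample effective divisors, of dimension $d-e$, and $y \in Y(k)$.
Then the morphism
\[
\pi_1^{\mathrm{isoc}}(Y, y) \to \pi_1^{\mathrm{isoc}}(X, y)
\]
is faithfully flat when $\dim Y \geq 1$ and is an isomorphism when $\dim Y \geq 2$.
\end{cor}

\begin{proof}
An ample divisor lowers the dimension of a projective variety by at most one.
Hence all partial intersections have the expected dimension and are local complete intersections.
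We apply the theorem $e$ times.
Note that $Y$ is connected by full faithfulness.
\end{proof}

\begin{cor}
If $K$ is endowed with a lifting of Frobenius, then theorem \ref{hyper} also holds for convergent $F$-isocrystals.
\end{cor}

\begin{proof}
Restriction commutes with pullback by Frobenius.
By full faithfulness, the Frobenius structures on $E$ and on $E_{|Y}$ correspond bijectively.
By exactness and faithfulness, the compatibility of a morphism or of a subobject with these structures can be checked on $Y$.
\end{proof}

\begin{xmp}
\begin{enumerate}
\item
An isocrystal on $\mathbb P^N_k$ is an algebraic connection on $\mathbb P^N_K$ and is therefore constant.
Hence every convergent isocrystal on a complete intersection of dimension at least $2$ in $\mathbb P^N_k$ is constant, whatever the singularities.
\item
The second assertion of the theorem fails for $d = 2$.
A smooth plane cubic has a non-zero first rigid cohomology group, and carries a non-constant unipotent isocrystal.
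\item
Some hypothesis on the singularities is needed.
If $X$ is the union of two copies of $\mathbb P^3$ that meet at one point, then a general hyperplane section is disconnected and restriction is not full.
\end{enumerate}
\end{xmp}

\section{Open varieties}

On an open variety, the curve has to be positive enough with respect to the ramification.
For abelian \'etale covers, this principle is made precise by Moritz Kerz and Shuji Saito in \cite{KerzSaito14}.
In our setting, a large degree brings the nearby fibers of the equations of the curve so close to each other at infinity that the Taylor isomorphism connects them.

\subsection{Ramification}

Let $z$ denote the coordinates on $\mathbb A^d_k$.
An overconvergent isocrystal on $\mathbb A^d_k$ is represented by a $\nabla$-module on $\mathbb D^d(\rho)$ for all radii $\rho > 1$ close to $1$.

\begin{dfn}
Let $b \geq 1$ be a real number.
An overconvergent isocrystal $E$ on $\mathbb A^d_k$ has \emph{ramification bounded by $b$} if, for all radii $\rho > 1$ close to $1$, there is a horizontal isomorphism $\epsilon \colon p_2^*E \simeq p_1^*E$ on
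\[
\{(z, z') \colon \|z\| \leq \rho,\ \|z' - z\| < \rho^{1-b}\}
\]
which is the identity on the diagonal.
\end{dfn}

This condition is stable under direct sums, tensor products and duals.
By rigidity, it is also stable under subquotients.
If it holds for $E$, it therefore holds for all objects of $\langle E \rangle$.

\begin{lem} \label{finite}
Any overconvergent isocrystal on $\mathbb A^d_k$ has ramification bounded by some $b$.
\end{lem}

\begin{proof}
Let $M$ be the module of sections on some $\mathbb D^d(\rho_0)$ with $\rho_0 > 1$.
We write it as a direct summand of a finite free module.
The Gauss norms then induce norms $\|-\|_\rho$ on $M$ for $1 \leq \rho \leq \rho_0$, and $\log \|m\|_\rho$ is a convex function of $\log \rho$.
For $m \in M$, set
\[
\gamma(\rho) := \limsup_{|\nu| \to \infty} \left\| \frac{1}{\nu!} \partial^\nu m \right\|_\rho^{1/|\nu|}.
\]
Convergence of the Taylor series on the tube of the diagonal gives $\gamma(1) \leq 1$.
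The operators $\partial_i$ are bounded for $\|-\|_{\rho_0}$ and $|\nu!| \geq |p|^{|\nu|}$, so that $\gamma(\rho_0) \leq \rho_0^{b-1}$ for some $b \geq 1$ that does not depend on $m$.
By convexity, $\gamma(\rho) \leq \rho^{b-1}$ for all $\rho$ in between.
The Taylor series therefore define a horizontal map $p_2^*E \to p_1^*E$ on the required domain.
It is the identity on the diagonal, and an isomorphism by rigidity.
\end{proof}

\subsection{Curves in affine space}

We assume that $d \geq 2$ and write $z = (y, x_1, \ldots, x_{d-1})$.

\begin{dfn}
A \emph{transversal curve of type $n$} in $\mathbb A^d_k$ is the zero locus of $d-1$ polynomials of degree $n$ whose homogeneous parts of degree $n$ define a finite \'etale subscheme of $\mathbb P^{d-1}_k$ that does not meet the hyperplane $y = 0$.
\end{dfn}

\begin{xmp}
Assume that $p \nmid n$, and let $g_1, \ldots, g_{d-1} \in k[y]$ be monic polynomials of degree $n$ whose product is separable.
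They exist for all large $n$: take split polynomials if $k$ is infinite and distinct irreducible ones if $k$ is finite.
The equations $x_i^n = g_i(y)$ define a transversal curve of type $n$.
It is smooth because, at any of its points, at most one $x_i$ vanishes, in which case $g_i'(y) \neq 0$.
\end{xmp}

\begin{thm} \label{affine}
Let $C \subset \mathbb A^d_k$ be a transversal curve of type $n$ and $E$ an overconvergent isocrystal on $\mathbb A^d_k$ with ramification bounded by $b < n$.
Then any subobject of $E_{|C}$ comes from a subobject of $E$, and restriction is an equivalence $\langle E \rangle \simeq \langle E_{|C} \rangle$.
\end{thm}

\begin{proof}
The second assertion follows from the first one, applied to all objects of $\langle E \rangle$, and from lemma \ref{criterion}.

Lift the equations of $C$ to polynomials $h_1, \ldots, h_{d-1} \in \mathcal V[z]$ of degree $n$, and let $h_i^+$ be their homogeneous parts of degree $n$.
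The forms $y, h_1^+, \ldots, h_{d-1}^+$ have no common non-trivial zero modulo $\pi$, hence none in characteristic zero.
It follows that $(y, h) \colon \mathbb A^d_K \to \mathbb A^d_K$ is finite, and therefore flat.
It also follows that
\begin{equation} \label{growth}
\|z\| \leq \max(1, |y|, \|h\|^{1/n})
\end{equation}
everywhere, since otherwise, dividing $z$ by its largest coordinate and reducing would produce such a zero.
For radii $\rho \geq 1$ and $\mu \leq \rho^n$, we set
\[
\Omega_\rho(\mu) := \{|y| \leq \rho,\ \|h\| \leq \mu\} \quad \text{and} \quad \Sigma_\rho(\mu) := \{|y| = \rho,\ \|h\| \leq \mu\}.
\]
These are affinoid domains of $\mathbb D^d(\rho)$, and $\Omega_\rho(\mu)$ is finite and flat over $\mathbb D^1(\rho) \times \mathbb D^{d-1}(\mu)$.

Let $F$ be a subobject of $E_{|C}$.
It is a $\nabla$-submodule of $E$ on an open neighborhood of $\tube{C} = \{|y| \leq 1,\ \|h\| < 1\}$.
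Set $\eta := |\pi|$.
When $\rho$ decreases to $1$, the compact sets $\Omega_\rho(\eta)$ decrease to $\Omega_1(\eta) \subset \tube{C}$.
We can thus fix $\rho > 1$ such that $F$ is defined on $\Omega_\rho(\eta)$ and $\epsilon(z, z')$ is defined for $\|z\| \leq \rho$ and $\|z' - z\| < \rho^{1-b}$.
Since $b < n$, we can then fix a radius $\mu$ such that
\[
1 < \mu < \rho^{n-b}.
\]

We first extend $F$ to $\Sigma := \Sigma_\rho(\mu)$.
On $\Sigma$, the functions $w_i := x_i/y$ are bounded by $1$.
The polynomials
\[
G_i(T) := y^{-n} h_i(y, yT) \in \mathcal V[y^{-1}][T_1, \ldots, T_{d-1}]
\]
are congruent to $h_i^+(1, T)$ modulo $y^{-1}$, and $\|G(w)\| = \rho^{-n}\|h\| < 1$.
At each point of $\Sigma$, the reduction of $w$ is therefore a point of the \'etale scheme defined by the $h_i^+$.
Hence the jacobian determinant of $G$ at $w$ has absolute value $1$ everywhere on $\Sigma$.
Newton's method converges uniformly, to a tuple $w'$ of functions on $\Sigma$ such that $G(w') = 0$ and $\|w' - w\| \leq \rho^{-n}\|h\|$ at each point.
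For $|\tau| \leq 1$, set
\[
z_\tau := \big(y,\ y\,(w + \tau(w' - w))\big).
\]
We have $z_0 = z$.
Since $G$ has coefficients bounded by $1$ and $G(w') = 0$, we also have
\[
\|h(z_\tau)\| \leq \rho^n \|w' - w\| \leq \|h(z)\|, \quad h(z_1) = 0 \quad \text{and} \quad \|z_\tau - z\| \leq \rho^{1-n}\mu < \rho^{1-b}.
\]
In particular, $z \mapsto z_1$ sends $\Sigma$ into $\Omega_\rho(\eta)$, and we can define a $\nabla$-submodule of $E_{|\Sigma}$ by
\[
F_\Sigma := \epsilon(z, z_1)(z_1^*F).
\]
It is equal to $F$ on $\Sigma_\rho(\eta)$.
Indeed, $(z, \tau) \mapsto z_\tau$ sends $\Sigma_\rho(\eta) \times \mathbb D^1(1)$ into $\Sigma_\rho(\eta)$.
On this product, the $\nabla$-submodules $\epsilon(z, z_\tau)(z_\tau^*F)$ and $z^*F$ agree along $\tau = 0$, hence everywhere by rigidity.

By gluing, we obtain a $\nabla$-submodule of $E$ on $\Sigma_\rho(\mu) \cup \Omega_\rho(\eta)$.
This is the inverse image of a Hartogs figure in $\mathbb D^1(\rho) \times \mathbb D^{d-1}(\mu)$.
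By proposition \ref{cover}, it extends to a $\nabla$-submodule $F'$ of $E$ on $\Omega_\rho(\mu)$.
Since $\rho > 1$ and $\mu > 1$, this domain is a neighborhood of $\mathbb D^d(1)$, and $F'$ is a subobject of the isocrystal $E$.
Finally, $\tube{C}$ is finite and flat over the product of a closed disc and an open polydisc, so that each of its connected components meets $\Omega_1(\eta)$.
By rigidity, $F'$ and $F$ have the same germ along $\tube{C}$.
\end{proof}

\begin{xmp}
The inequality $b < n$ cannot be improved.
Assume that $p \nmid n$ and that $K$ contains an element $\varpi$ with $\varpi^{p-1} = -p$.
The Taylor isomorphism of the Dwork isocrystal $(\mathcal O, \mathrm d + \varpi\, \mathrm dh_1)$ is $\exp(\varpi(h_1(z') - h_1(z)))$, so that its ramification is bounded by $n$.
This isocrystal is not constant, but its restriction to $C$ is.
\end{xmp}

\subsection{The curve theorem}

The general case reduces to affine space by two results of Kedlaya, neither of which involves Frobenius.

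\begin{thm}[Kedlaya] \label{kedlaya}
Let $X$ be a smooth connected variety of dimension $d$.
\begin{enumerate}
\item There is a dense open subset of $X$ which is finite \'etale over $\mathbb A^d_k$.
\item If $U$ is a dense open subset of $X$ and $E \in \Isoc^\dagger(X)$, then any subobject of $E_{|U}$ in $\Isoc^\dagger(U)$ comes from a subobject of $E$.
\end{enumerate}
\end{thm}

\begin{proof}
See theorem 1 of \cite{Kedlaya05} and proposition 5.3.1 of \cite{Kedlaya07}.
\end{proof}

We will also use the direct image $\phi_*$ of overconvergent isocrystals along a finite \'etale morphism $\phi$ (\cite{Tsuzuki02}, section 5).
It is given by restriction of scalars along a finite \'etale lifting.
Hence it is exact, it commutes with base change, it satisfies the projection formula, and the adjunction map $\phi^*\phi_*E \to E$ is surjective.

\begin{thm}[Curve theorem] \label{curve}
Let $X$ be a smooth geometrically connected variety of dimension $d \geq 2$ and $E$ an overconvergent isocrystal on $X$.
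Then there exists a smooth geometrically connected locally closed curve $C \subset X$ such that restriction is an equivalence
\[
\langle E \rangle \simeq \langle E_{|C} \rangle.
\]
\end{thm}

\begin{proof}
Choose a dense open subset $U \subset X$ and a finite \'etale morphism $\phi \colon U \to \mathbb A^d_k$.
By lemma \ref{finite}, the isocrystal
\[
E_0 := \phi_*(E_{|U}) \oplus \phi_*\mathcal O
\]
has ramification bounded by some $b$.
Let $C_0 \subset \mathbb A^d_k$ be a smooth transversal curve of type $n > b$.
We set $C := \phi^{-1}(C_0)$, which is a smooth curve, and we still write $\phi$ for the map $C \to C_0$.

Let $E' \in \langle E \rangle$.
Since $E_{|U}$ is a quotient of $\phi^*E_0$, the isocrystal $E'_{|U}$ is a subquotient of $\phi^*E_1$ for some $E_1 \in \langle E_0 \rangle$.
Then $\phi_*(E'_{|U})$ is a subquotient of $E_1 \otimes \phi_*\mathcal O$, and its ramification is bounded by $b$.

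Let $F$ be a subobject of $E'_{|C}$.
By theorem \ref{affine}, $\phi_*F$ is the restriction to $C_0$ of a subobject $G$ of $\phi_*(E'_{|U})$.
The image of the composite map
\[
\phi^*G \to \phi^*\phi_*(E'_{|U}) \to E'_{|U}
\]
restricts on $C$ to the image of $\phi^*\phi_*F$ in $E'_{|C}$, which is $F$.
By theorem \ref{kedlaya}, this image comes from a subobject of $E'$.

Restriction to $C$ preserves ranks and thus kills no non-zero object.
By lemma \ref{criterion}, it is fully faithful on $\langle E \rangle$, with essential image stable under subquotients.
This image is therefore $\langle E_{|C} \rangle$.
Finally, full faithfulness for the constant isocrystal gives $\mathrm H^0_{\mathrm{rig}}(C/K) = \mathrm H^0_{\mathrm{rig}}(X/K) = K$, so that $C$ is geometrically connected.
\end{proof}

The curve only depends on $E$ through the bound $b$.
One single curve therefore serves for all the isocrystals on $X$ whose direct image by $\phi$ has ramification bounded by a given number.

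\end{document}
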